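\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\def\eps{\varepsilon}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\pE{\widetilde{\mathbb E}}
\def\sT{{\sf T}}
\def\SDP{{\sf SDP}}
\def\sep{{\rm sep}}
\def\dom{{\rm dom}}
\def\supp{{\rm supp}}
\def\cW{{\cal W}}
\def\cF{{\cal F}}
\def\bA{{\boldsymbol A}}
\def\bB{{\boldsymbol B}}
\def\bE{{\boldsymbol E}}
\def\bI{{\boldsymbol I}}
\def\bL{{\boldsymbol L}}
\def\bM{{\boldsymbol M}}
\def\bQ{{\boldsymbol Q}}
\def\bY{{\boldsymbol Y}}
\def\bLam{{\boldsymbol \Lambda}}
\def\bfe{{\boldsymbol e}}
\def\bff{{\boldsymbol f}}

\title{The Limits of the Sum-of-Squares Hierarchy for Motif Detection}
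\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of certifying that an Erd\H{o}s--R\'enyi graph with $n$ vertices and constant edge probability contains no copy of a given graph $H$, called a motif. The standard tool is the sum-of-squares hierarchy of semidefinite relaxations. Lower bounds for the whole hierarchy were known for cliques and a few related structures. For general motifs, only the basic relaxation had been analyzed.

We prove a lower bound that applies to every motif. Suppose that a graph $G$ on $n$ vertices has signed counts of small subgraphs of the same order as in a random graph, and that a graph $H$ on at most $n^{1-\eps}$ vertices has the same property. Then a fixed level of the hierarchy cannot refute that $H$ is an induced subgraph of $G$. The statement is deterministic and all constraints hold exactly. It follows that every motif certified by the hierarchy is also certified by counting subgraphs of constant size, at the price of replacing $n$ by $n^{1-\eps}$.

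In particular, the hierarchy fails on all motifs with at most $n^{1-\eps}$ vertices and maximum degree at most $n^{1/2-\eps}$, and the exponent $1/2$ is optimal. It also fails on a random motif with $n^{1-\eps}$ vertices, which is the setting of the planted random subgraph conjecture.
\end{abstract}

\section{Introduction}

A recurring task in the study of biological and social networks is to decide whether a prescribed pattern, or motif, occurs in an observed graph \cite{Milo}. Javadi and Montanari \cite{JM} formalized it as a test between two laws on graphs with $n$ vertices. Under $\P_{0,n}$, edges are independent and have probability $q\in(0,1)$. Under $\P_{1,n}$, a copy of a known graph $H_n$ is added at a random location. They showed that the statistical difficulty of small motifs is governed by their maximum density. They also analyzed a semidefinite programming (SDP) relaxation of the search for $H_n$, and proved that it fails when the top eigenvalue of $H_n$ is below a constant multiple of $\sqrt n$.

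A test based on a relaxation never misses a copy of the motif. It therefore does more than distinguish the two laws.

\begin{definition}
A test $T$, with values in $\{0,1\}$, \emph{certifies} the motif $H_n$ if $T(G)=1$ for every graph $G$ on $n$ vertices that contains a copy of $H_n$, and $\P_{0,n}(T(G)=1)\to0$.
\end{definition}

The SDP of \cite{JM} sits at the bottom of the sum-of-squares (SoS) hierarchy \cite{Las,Par}, each fixed level of which has polynomial size. This leads to three questions:
\begin{itemize}
\item Which motifs can be certified by higher levels of the hierarchy?
\item Can a simpler algorithm do as well?
\item Does the top eigenvalue remain the relevant feature of the motif?
\end{itemize}
We address them as follows.
\begin{enumerate}
\item Section \ref{sec:SDP} contains the main theorem. We measure how random a graph looks by one number $r_D$, computed from its signed counts of subgraphs with at most $D$ vertices. If $r_D(G)$ is about $\sqrt n$ and $r_D(H)\le n^{1/2-\eps}$, then the hierarchy has a solution that behaves exactly like an induced copy of $H$ in $G$.
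\item Section \ref{sec:cert} deduces a threshold for arbitrary motifs. Let $r_D^*(H)$ be the least value of $r_D$ among graphs containing $H$. If $r_D^*(H)>\sqrt n\log n$, counting subgraphs certifies $H$. If $r_D^*(H)\le n^{1/2-\eps}$, the hierarchy fails.
\item Section \ref{sec:degree} bounds $r_D^*$ by the maximum degree and the square root of the number of vertices. This gives an explicit lower bound with the optimal exponent. It also answers the third question in the negative. Some motifs with top eigenvalue $n^{1/4+\eps}$ can be certified, while others with top eigenvalue $n^{1-\eps}$ defeat every fixed level.
\end{enumerate}
Examples and proofs are in the appendices. Throughout, $q$ and the level of the hierarchy are fixed as $n$ grows.

\subsection{Related work}

Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHK} proved that the hierarchy cannot refute cliques of size $n^{1/2-\eps}$ in a random graph, and Pang \cite{Pang} extended this to an exact constraint on the size of the clique. Later lower bounds concern dense subgraphs on at most $\sqrt n$ vertices \cite{PR,JPRX}, colorings \cite{PX}, and several cliques of total size below $\sqrt n$ \cite{MR}. Each is tailored to one structure. Many of them hold at growing levels, which ours does not. For graph isomorphism, SoS lower bounds are known on specially constructed instances \cite{OWWZ}. Kunisky and Yu \cite{KY} prove a deterministic degree-four lower bound for cliques in Paley graphs.

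Hopkins et al.\ \cite{HKP} showed that, for problems that are robust to resampling most of the input, SoS can be replaced by the top eigenvalue of a low-degree matrix polynomial. They conjectured that a scalar polynomial suffices. Our theorem is a statement of this scalar kind for subgraph containment. It needs neither robustness nor a planted distribution, and its polynomials have constant degree. The planted random subgraph conjecture of Abram et al.\ \cite{ABI} asserts that a known random graph on $n^{1-\eps}$ vertices is undetectable when planted as an induced subgraph. Bogdanov, Jones, Rosen and Zadik \cite{BJRZ} verified it for low-degree polynomials. We give the corresponding SoS lower bound for certification.

For tests that need not certify, the limits of low-degree polynomials for arbitrary motifs are studied in \cite{YZZ,EH}. Certification can be much harder than detection, because a motif can be planted quietly \cite{BBKMW,KVWX}. Theorem \ref{thm:quiet} below is a quiet planting of this type.

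Our proof builds on \cite{BHK}. We take from that paper the pseudo-calibrated candidate, the splitting of ribbons at extremal separators, and the recursive treatment of intersections. Our norm estimate adapts the trace argument of Ahn, Medarametla and Potechin \cite{AMP}. Three steps are specific to the present problem. The norm estimate is deterministic and applies to a whole sequence of intersecting ribbons. Intersections occur separately in $H$ and in $G$, and we trade one kind against the other by uncrossing separators. Finally, we prove positivity only on a subspace, and conclude from a rank bound that the exact constraints provide.

\subsection{Notations}

We write $v(H)$, $e(H)$, $\Delta(H)$ and $\bA_H$ for the number of vertices, number of edges, maximum degree and adjacency matrix of $H$, and $\lambda_1$ for the top eigenvalue. We set $(n)_k=n!/(n-k)!$. Matrix norms are operator norms. For distinct vertices $u,u'$ of a graph $G$, let
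\[
\widehat G_{uu'}=\frac{(\bA_G)_{uu'}-q}{\sqrt{q(1-q)}},\qquad \widehat G_{uu}=0 .
\]
For vertex sets $S,T$ of a graph, $\sep(S,T)$ is the least size of a set of vertices that meets every path from $S$ to $T$, including paths with a single vertex. We say that $S$ is \emph{linked} to $T$ if $\sep(S,T)=|S|$. The letter $C$ denotes constants that may depend on the fixed parameters, but not on $n$, $G$ or $H$.

We use hypercontractivity in the following form \cite[Chapter 10]{OD}. If $f$ is a polynomial of degree $k$ in independent Bernoulli$(q)$ variables, then $\|f\|_p\le C(p,k,q)\|f\|_2$ for every $p<\infty$.

\section{Limits on semidefinite relaxations}
\label{sec:SDP}

Let $\Omega=V(H)\times V(G)$. A \emph{point} $(x,u)\in\Omega$ stands for the decision to map $x$ to $u$. Two points \emph{clash} if they agree in at least one coordinate. A set $P$ of points is a \emph{matching} if no two distinct points of $P$ clash. It is then an injection from a set $\dom P\subseteq V(H)$ into $V(G)$. It is a \emph{partial isomorphism} if it preserves both edges and non-edges.

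\begin{definition}\label{def:sol}
Let $d\ge2$. A \emph{level-$d$ solution} is a real function $y$ on the subsets of $\Omega$ of size at most $2d$ such that:
\begin{enumerate}[(a)]
\item $y(\emptyset)=1$, and $y(P)=0$ unless $P$ is a matching.
\item $\sum_{u\in V(G)}y(P\cup\{(x,u)\})=y(P)$ whenever $|P|<2d$ and $x\notin\dom P$.
\item The matrix $(y(U\cup V))$, indexed by matchings of size at most $d$, is positive semidefinite.
\end{enumerate}
It is an \emph{induced pseudo-copy} of $H$ in $G$ if $y(P)=0$ unless $P$ is a partial isomorphism.
\end{definition}

Equivalently, $y(P)=\pE\prod_{\omega\in P}z_\omega$ for a degree-$2d$ pseudo-expectation $\pE$ over the indicator variables $z_\omega$ of an injection. The level-$d$ relaxation of the quadratic assignment problem is
\[
\SDP_d(G;H)=\max_y\ \sum_{x,x',u,u'}(\bA_H)_{xx'}(\bA_G)_{uu'}\,y(\{(x,u),(x',u')\}).
\]
On any $d$ vertices of $H$, a solution is a probability distribution over injections. Hence $\SDP_d(G;H)\le 2e(H)$, with equality if $G$ contains a copy or an induced pseudo-copy of $H$. The test $T_d$ outputs $1$ if equality holds. The matrix $(y(\{\omega,\omega'\}))$ is feasible for the SDP of \cite{JM}, so $T_d$ is at least as strong as the test studied there.

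The \emph{signed count} of a graph $F$ in $G$ is
\[
S(F,G)=\sum_{\varphi:V(F)\to V(G)\ \text{injective}}\ \prod_{ij\in E(F)}\widehat G_{\varphi(i)\varphi(j)} .
\]

\begin{definition}
The \emph{count radius} $r_D(G)$ is the least $r\ge\sqrt{v(G)}$ such that $|S(F,G)|\le r^{v(F)}$ for all graphs $F$ with at most $D$ vertices, none of them isolated.
\end{definition}

Under $\P_{0,n}$ we have $\E\,S(F,G)^2\le v(F)!\,n^{v(F)}$ for each such $F$. By Markov's inequality,
\begin{equation}\label{eq:typical}
\P_{0,n}\big(r_D(G)\le\sqrt n\log n\big)\to1 .
\end{equation}

\begin{theorem}\label{thm:main}
Fix $q\in(0,1)$, $\eps\in(0,1/4)$ and $d\ge2$. There is an integer $D=O(d^3/\eps^2)$ such that the following holds for all large $n$. If $G$ has $n$ vertices and
\[
r_D(G)\le\sqrt n\log n,\qquad r_D(H)\le n^{1/2-\eps},
\]
then there is a level-$d$ induced pseudo-copy of $H$ in $G$.
\end{theorem}

Neither graph is assumed to be random, and no relation between them is required. In particular, the theorem turns low-degree lower bounds into SoS lower bounds.

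\begin{corollary}\label{cor:ld}
Let $\mu_m$ be a law on graphs with $m\le n^{1-\eps}$ vertices. Assume that for every $k$ there is a constant $C_k$ such that $|\E_{\mu_m}f|\le C_k(\E_{0,m}f^2)^{1/2}$ for all polynomials $f$ of degree at most $k$ in the edge indicators. Let $H\sim\mu_m$ and $G\sim\P_{0,n}$. Then, for every fixed $d$, with high probability there is a level-$d$ induced pseudo-copy of $H$ in $G$.
\end{corollary}

\begin{remark}
Taking $\mu_m=\P_{0,m}$ shows that SoS cannot refute that a random graph on $n^{1-\eps}$ vertices is an induced subgraph of an independent random graph on $n$ vertices.
\end{remark}

\begin{remark}
The conclusion transfers to other formulations. For $B\subseteq V(H)$, put $X_u=\sum_{x\in B}z_{(x,u)}$. Under $\pE$ these variables are Boolean and sum to $|B|$. Within the degree bound, they also induce in $G$ exactly the subgraph counts of $H[B]$. So a clique or a dense subgraph of $H$ yields a solution of the usual SoS relaxation of that problem in $G$.
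\end{remark}

\section{Computationally efficient certificates}
\label{sec:cert}

Define the \emph{count test} $T_{\rm count}$ to output $1$ if $r_D(G)>\sqrt n\log n$. It runs in time $n^{O(D)}$ and does not depend on the motif. Its reach is described by
\[
r_D^*(H)=\min\{\,r_D(H'):\ H'\text{ contains a copy of }H\,\},
\]
where $H'$ may have more vertices than $H$ and the copy need not be induced.

\begin{theorem}\label{thm:threshold}
Let $q,\eps,d,D$ be as in Theorem \ref{thm:main}, and let $H_n$ be any sequence of graphs.
\begin{enumerate}[(i)]
\item If $r_D^*(H_n)>\sqrt n\log n$ for all large $n$, then $T_{\rm count}$ certifies $H_n$.
\item With high probability under $\P_{0,n}$, we have $\SDP_d(G;H)=2e(H)$ simultaneously for all $H$ with $r_D^*(H)\le n^{1/2-\eps}$.
\end{enumerate}
Consequently, if $T_d$ certifies $H_n$ in graphs on $n$ vertices, then $T_{\rm count}$ certifies $H_n$ in graphs on $\lfloor n^{1-3\eps}\rfloor$ vertices.
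\end{theorem}

\begin{remark}
In case (ii), the relaxation has the same value under $\P_{0,n}$ and $\P_{1,n}$. No other threshold on this value can therefore help.
\end{remark}

\begin{remark}
The theorem compares the hierarchy with counting in one direction. We do not claim that $T_d$ succeeds whenever $r_D^*$ is large. Nor do we give an efficient way to compute $r_D^*(H)$ in general: it enters the proof that the count test is sound for $H$, but not the test itself.
\end{remark}

\section{The case of motifs with small degrees}
\label{sec:degree}

A motif with many edges has large signed counts. The next result shows that they can be cancelled by adding vertices, provided the degrees are not too large.

\begin{theorem}\label{thm:quiet}
Fix $q$, $D$ and $\delta\in(0,1)$. Let $H_0$ have $k\le s^2$ vertices and maximum degree at most $s$. Let $H$ be the union of $H_0$ and a graph drawn from $\P_{0,k}$ on the same vertices. As $s\to\infty$, uniformly in $H_0$, with high probability $r_D^*(H)\le s^{1+\delta}$. In particular, $r_D^*(H_0)\le s^{1+\delta}$ for all large $s$.
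\end{theorem}

\begin{theorem}\label{thm:degree}
Fix $q\in(0,1)$ and $\eps\in(0,1/4)$. The following hold with high probability under $\P_{0,n}$.
\begin{enumerate}[(i)]
\item For any fixed $d$, we have $\SDP_d(G;H)=2e(H)$ for all $H$ with $v(H)\le n^{1-\eps}$ and $\Delta(H)\le n^{1/2-\eps}$.
\item For some $d=O(1/\eps)$, we have $\SDP_d(G;H)<2e(H)$ for all $H$ that contain a complete bipartite graph $K_{a,b}$ with $a\ge n^\eps$ and $b\ge n^{1/2+\eps}$.
\end{enumerate}
\end{theorem}

Part (ii) adapts the biclique certificate of Buhai, Kothari and Steurer \cite{BKS}. We include it to show that part (i) is sharp.

\begin{remark}
Take any graph of maximum degree at least $\sqrt n$, and replace each vertex by $\lceil n^\eps\rceil$ twins. The result falls under (ii). Thus, up to such a blow-up, the maximum degree determines whether the hierarchy certifies a motif with at most $n^{1-\eps}$ vertices.
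\end{remark}

\begin{remark}
Since $\Delta(H)\le\lambda_1(\bA_H)^2$, every fixed level fails when $v(H)\le n^{1-\eps}$ and $\lambda_1(\bA_H)\le n^{1/4-\eps}$. The bicliques in (ii) can have top eigenvalue of order $n^{1/4+\eps}$. So the exponent $1/2$ in the eigenvalue barrier of \cite[Theorem 5]{JM} becomes exactly $1/4$ for the hierarchy.
\end{remark}

\appendix

\section{Examples}

\begin{example}
Theorem \ref{thm:degree}(i) applies to a clique of size $n^{1/2-\eps}$, recovering the fixed-level case of \cite{BHK,Pang}. It applies equally to $n^{1/2}$ disjoint cliques of this size. For small $\eps$, planting these is detected by counting edges, yet no fixed level certifies their absence.
\end{example}

\begin{example}
Let $H_n$ be a hypercube with $n^{\gamma+o(1)}$ vertices, where $2/\log_2(1/q)<\gamma<1$. It is statistically detectable by \cite[Theorem 1]{JM}. Its degree is logarithmic, so every fixed level fails.
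\end{example}

\begin{example}
Let $H$ be a random graph with $k\le n^{1-\eps}$ vertices and edge probability $p\ge q$. It is the union of a graph from $\P_{0,k}$ and an independent random graph with edge probability $(p-q)/(1-q)$. If $(p-q)k\le n^{1/2-\eps}$, Theorems \ref{thm:threshold} and \ref{thm:quiet} show that every fixed level fails with high probability. This holds although $\lambda_1(\bA_H)$ is of order $k$.

Conversely, $\|\widehat G\|=O(\sqrt n)$ with high probability. Applying this to the vector $X_u=\sum_xz_{(x,u)}$ gives $\SDP_2(G;H)\le qk(k-1)+Ck\sqrt n$. So level two succeeds once $(p-q)k$ exceeds a large multiple of $\sqrt n$.
\end{example}

\section{Proofs: graph matrices}

We define $S(F,G)$ for a loopless multigraph $F$ by counting edges with multiplicity. A vertex of $F$ is \emph{loose} if it meets no edge of multiplicity one. Let $\ell(F)$ be the number of loose vertices.

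\begin{lemma}\label{lem:multi}
If $v(F)\le D$, then $|S(F,G)|\le C\,r_D(G)^{v(F)+\ell(F)}$, where $C$ depends only on $F$ and $q$.
\end{lemma}
\begin{proof}
An off-diagonal entry of $\widehat G$ takes two values, so its powers are affine functions of it. Hence $S(F,G)$ is a bounded linear combination of counts $S(F',G)$, where $F'$ is a simple graph on $V(F)$ containing all edges of multiplicity one. Such an $F'$ has $i\le\ell(F)$ isolated vertices. Each contributes a factor at most $v(G)\le r_D(G)^2$. The rest of $F'$ contributes at most $r_D(G)^{v(F)-i}$.
\end{proof}

A \emph{layered graph} $\alpha$ consists of simple graphs $\alpha_1,\dots,\alpha_k$ on possibly overlapping vertex sets $X_1,\dots,X_k$, and two \emph{ends} $U\subseteq X_1$ and $V\subseteq X_k$. Put $X=\bigcup_iX_i$ and
\[
I_i=X_i\cap\Big(U\cup\bigcup_{j<i}X_j\Big),\qquad O_i=X_i\cap\Big(V\cup\bigcup_{j>i}X_j\Big).
\]
We require the isolated vertices of $\alpha_i$ to lie in $I_i\cup O_i$. The \emph{cost} of $\alpha$ is
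\[
\kappa(\alpha)=\sum_{i=1}^k\big(|X_i|-\sep_{\alpha_i}(I_i,O_i)\big).
\]
Since $\sep_{\alpha_i}(I_i,O_i)\le\min(|I_i|,|O_i|)$, we have
\begin{equation}\label{eq:costlow}
\kappa(\alpha)\ge|X|-\min(|U|,|V|).
\end{equation}
The matrix $\bM_\alpha(G)$ has rows indexed by injections $U\to V(G)$ and columns indexed by injections $V\to V(G)$. An entry is the sum of $\prod_i\prod_{e\in E(\alpha_i)}\widehat G_{\varphi(e)}$ over all injections $\varphi:X\to V(G)$ that extend both indices.

\begin{lemma}\label{lem:norm}
If $t\ge1$ is an integer and $D\ge2t|X|$, then $\|\bM_\alpha(G)\|\le C\,r_D(G)^{\kappa(\alpha)+|U|/t}$.
\end{lemma}
\begin{proof}
The trace of $(\bM_\alpha\bM_\alpha^\sT)^t$ is a sum over injections $\varphi_1,\dots,\varphi_{2t}$ of $X$. Cyclically consecutive injections agree alternately on $V$ and on $U$. Grouping terms by the coincidences among their values gives a bounded number of counts $S(F,G)$, where $F$ is the union of the $2t$ images of $\alpha$. By Lemma \ref{lem:multi}, it suffices to prove that $v(F)+\ell(F)\le2|U|+2t\kappa(\alpha)$.

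List the $2tk$ layers in order, reversing the even copies of $\alpha$. Call a vertex of a given layer \emph{old} if it lies in $\varphi_1(U)$ or in an earlier layer. Call it \emph{recurring} if it lies in $\varphi_1(U)$ or in a later layer. In a copy of $\alpha_i$, one of $I_i,O_i$ consists of old vertices and the other of recurring vertices.

Let $J$ be the set of old vertices of the layer, and let $N$ be the set of its loose, non-recurring vertices. A vertex outside $\varphi_1(U)$ is non-old in exactly one layer and non-recurring in exactly one layer. Hence
\[
v(F)+\ell(F)\le2|U|+\sum_{\text{layers}}\big(|X_i|-|J|+|N|\big).
\]
An edge of the layer at a vertex of $N$ also occurs in another layer, which must be an earlier one. So both its endpoints are old. A vertex of $N$ with no edge in the layer is old as well, since it lies in $I_i\cup O_i$. Thus $J$ contains $N$ and all neighbors of $N$ in the layer. On a path from an old vertex to a recurring one, the first vertex outside $N$ therefore belongs to $J\setminus N$. This gives $|J|-|N|\ge\sep_{\alpha_i}(I_i,O_i)$, and summing over the layers completes the proof.
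\end{proof}

\section{Proofs: SDP hierarchy}

This appendix proves Theorem \ref{thm:main}. Note that $v(H)\le n^{1-2\eps}$. We set
\[
K=\lceil30d^2/\eps\rceil,\qquad t=\lceil8d/\eps\rceil,\qquad D=2t(K+d),
\]
and assume throughout that $n$ is large.

\subsection{The candidate solution}

For points $\omega=(x,u)$ and $\omega'=(x',u')$, let $g(\omega,\omega')=\widehat H_{xx'}\widehat G_{uu'}$. For a set $F$ of pairs of points, let $g(F)$ be the product of $g$ over these pairs. For a matching $P$, let
\[
w(P)=\prod_{\{\omega,\omega'\}\subseteq P}\big(1+g(\omega,\omega')\big).
\]
A factor equals $1/q$ for two edges, $1/(1-q)$ for two non-edges, and $0$ otherwise. So $w(P)=0$ unless $P$ is a partial isomorphism. In that case $w(P)\ge1$, and $w(P)$ depends only on $\dom P$.

For $|P|\le2d$, define
\begin{equation}\label{eq:y0}
y_0(P)=\sum_F\frac{g(F)}{(n)_{|P\cup\bigcup F|}},
\end{equation}
where $F$ ranges over the sets of pairs for which $P\cup\bigcup F$ is a matching of size at most $K$. Pairs inside $P$ can be included freely, so $w(P)$ is a factor of $y_0(P)$. Thus $y_0$ vanishes off partial isomorphisms.

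A \emph{ribbon} is a triple $R=(U,V,F)$, with $|U|,|V|\le d$, whose support $\supp R=U\cup V\cup\bigcup F$ is a matching. We regard it as a graph on its support, with ends $U_R=U$ and $V_R=V$. We put $g(R)=g(F)$ and $R^\sT=(V,U,F)$.

A \emph{chain} is a sequence of ribbons $c=R_1R_2\cdots R_k$ with $V_{R_i}=U_{R_{i+1}}$. Points of different ribbons are allowed to clash. The ends of $c$ are $U_c=U_{R_1}$ and $V_c=V_{R_k}$. We set
\[
|c|=\sum_i|\supp R_i|-\sum_{i<k}|V_{R_i}|,\qquad g(c)=\prod_ig(R_i),\qquad [c]=\frac{\theta^{|c|}g(c)}{(n)_{|c|}}\,\bE_{U_c,V_c}.
\]
Here $\theta$ is a formal variable. Matrices are indexed by matchings of size at most $d$, and $\bE_{U,V}$ is a matrix unit. All chains below have at most $4d+3$ ribbons, so $|c|\le(4d+3)v(H)<n$.

For a matrix polynomial in $\theta$, a subscript $j$ denotes the coefficient of $\theta^j$. A subscript $\le K$ denotes the sum of the coefficients up to degree $K$. Let $\bY(\theta)=\sum_R[R]$, summed over all ribbons. Then $\bY_{\le K}=(y_0(U\cup V))$.

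\subsection{Splitting a ribbon}

For a ribbon $R$ and $S\subseteq\supp R$, let $N(S)$ be the set of neighbors of $S$, and put
\[
\partial S=(U_R\cup N(S))\setminus S,\qquad b_R(S)=|\partial S|=|U_R\cup S\cup N(S)|-|S|.
\]
The last expression shows that $b_R$ is submodular. Moreover,
\begin{equation}\label{eq:sepmin}
\sep_R(U_R,T)=\min\{b_R(S):S\cap T=\emptyset\}.
\end{equation}
Indeed, $\partial S$ separates $U_R$ from $T$ if $S\cap T=\emptyset$. Conversely, any separator contains $\partial S$, where $S$ is the set reachable from $U_R$ after the separator is deleted.

The \emph{interior} of a ribbon $\sigma$ is $\sigma^\circ=\supp\sigma\setminus V_\sigma$. We call $\sigma$ \emph{left} if every edge meets $\sigma^\circ$, $\partial\sigma^\circ=V_\sigma$, and $b_\sigma(S)>|V_\sigma|$ for all $S\subsetneq\sigma^\circ$. Then $\sep_\sigma(U_\sigma,V_\sigma)=|V_\sigma|$. A left ribbon is either \emph{trivial}, meaning that $U_\sigma=V_\sigma$ and there are no edges, or satisfies $|U_\sigma|>|V_\sigma|$. A ribbon is \emph{middle} if each end is linked to the other.

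Suppose that $\sigma$ is left, $V_\sigma=U_{R'}$, and no point of $\sigma^\circ$ clashes with a point of $R'$. We then write $\sigma\circ R'$ for the ribbon with ends $U_\sigma,V_{R'}$ and the edges of both. Composition with a transposed left ribbon on the right is defined symmetrically.

\begin{lemma}\label{lem:split}
\begin{enumerate}[(i)]
\item Let $V_R\subseteq T\subseteq\supp R$. There is a unique way to write $R=\sigma\circ R'$ with $\sigma$ left, $T\subseteq\supp R'$, and $U_{R'}$ linked to $T$ in $R'$.
\item If $\sigma$ is left, then $\sigma\circ R'$ is left if and only if $R'$ is left.
\item Every ribbon can be written uniquely as $\sigma\circ\tau\circ\sigma'^\sT$ with $\sigma,\sigma'$ left and $\tau$ middle.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R=\sigma\circ R'$ with $\sigma$ left. For $S\subseteq\supp R'$, the boundary of $\sigma^\circ\cup S$ in $R$ equals the boundary of $S$ in $R'$. For any $S\subseteq\supp R$, submodularity therefore gives
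\begin{equation}\label{eq:sub}
b_R(S)\ge b_R(S\cup\sigma^\circ)+b_R(S\cap\sigma^\circ)-b_R(\sigma^\circ)\ge b_{R'}(S\setminus\sigma^\circ).
\end{equation}
The two sides are equal if and only if $S\supseteq\sigma^\circ$. Part (ii) follows from these two facts.

For (i), the minimizers in \eqref{eq:sepmin} are closed under intersection. Let $S_0$ be the smallest one. Give $\sigma$ the ends $U_R,\partial S_0$ and the edges meeting $S_0$. Give $R'$ the ends $\partial S_0,V_R$ and the other edges. Then $\sigma^\circ=S_0$ and $|\partial S_0|\le|U_R|\le d$. The choice of $S_0$ shows that $\sigma$ is left and that $U_{R'}$ is linked to $T$. Conversely, in any such decomposition, \eqref{eq:sub} shows that $\sigma^\circ$ is the smallest minimizer. This determines $\sigma$ and $R'$.

For (iii), apply (i) with $T=V_R$ to get $R=\sigma\circ R'$. Apply it to $R'^\sT$ with $T=U_{R'}$ to get $R'=\tau\circ\sigma'^\sT$, with $V_\tau$ linked to $U_\tau$. By \eqref{eq:sepmin} and \eqref{eq:sub}, attaching $\sigma'^\sT$ does not change the value of $\sep$ between the two ends. So $U_{R'}$ is linked to $V_{R'}$ if and only if $U_\tau$ is linked to $V_\tau$. This proves existence, and uniqueness follows from (i).
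\end{proof}

\subsection{An exact factorization}

Define
\[
\bL(\theta)=\sum_{\sigma\text{ left}}(\theta/n)^{|\sigma^\circ|}g(\sigma)\,\bE_{U_\sigma,V_\sigma}.
\]
This is the identity plus terms whose row index is larger in size than their column index.

Let $c$ be a chain, and let $\sigma,\sigma'$ be left ribbons with $V_\sigma=U_c$ and $V_{\sigma'}=V_c$. Let $Z(\sigma)$ be the set of points of $\sigma^\circ$ that clash with a point of $c$ or $\sigma'$. Define $Z(\sigma')$ symmetrically. The pair is \emph{clean for $c$} if both sets are empty. Put
\[
\bB(c)=\sum_{(\sigma,\sigma')\text{ clean for }c}[\sigma c\,\sigma'^\sT].
\]
By Lemma \ref{lem:split}(iii), $\bY=\sum_{\tau\text{ middle}}\bB(\tau)$.

The product $\bL[c]\bL^\sT$ differs from $\bB(c)$ in two ways: it includes pairs that are not clean, and it has slightly different weights. To account for the weights, write Newton's expansion
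\[
\frac{(n-r)_k}{n^k}=\sum_j\binom kj\,a(r,j).
\]
The coefficient of $n^{-i}$ on the left is a polynomial in $k$ of degree at most $2i$. Its $j$-th difference vanishes if $2i<j$. Hence, for bounded $r$ and $j$,
\begin{equation}\label{eq:a}
a(r,0)=1,\qquad|a(r,j)|\le Cn^{-j/2}.
\end{equation}

An \emph{extension} of $c$ consists of left ribbons $\gamma,\gamma'$ with $V_\gamma=U_c$ and $V_{\gamma'}=V_c$, and sets of \emph{marked} points $T\subseteq\gamma^\circ$ and $T'\subseteq\gamma'^\circ$. We require that
\begin{equation}\label{eq:ext}
U_\gamma\text{ is linked in }\gamma\text{ to }V_\gamma\cup T\cup Z(\gamma),
\end{equation}
and likewise for $\gamma'$.

\begin{lemma}\label{lem:rec}
For every chain $c$,
\[
\bL[c]\bL^\sT=\sum_{\text{extensions of }c}a\big(|c|,|T|+|T'|\big)\,\bB(\gamma c\,\gamma'^\sT).
\]
\end{lemma}
\begin{proof}
Since $(n)_{r+k}=(n)_r(n-r)_k$, Newton's expansion gives
\[
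\bL[c]\bL^\sT=\sum_{\sigma,\sigma'}\ \sum_{T\subseteq\sigma^\circ,\ T'\subseteq\sigma'^\circ}a\big(|c|,|T|+|T'|\big)\,[\sigma c\,\sigma'^\sT].
\]
Split $\sigma=\sigma_1\circ\gamma$ by Lemma \ref{lem:split}(i), with target set $V_\sigma\cup T\cup Z(\sigma)$. Split $\sigma'=\sigma_1'\circ\gamma'$ in the same way. By part (ii), $\gamma$ and $\gamma'$ are left. The interior of $\sigma_1$ avoids $Z(\sigma)$, so it does not clash with $c$ or $\sigma'$. It does not clash with $\gamma$ either, because $\sigma$ is a ribbon. Thus $(\sigma_1,\sigma_1')$ is clean for $\gamma c\,\gamma'^\sT$. This implies $Z(\gamma)=Z(\sigma)$ and $Z(\gamma')=Z(\sigma')$, so we have obtained an extension.

Conversely, take an extension and a pair $(\sigma_1,\sigma_1')$ that is clean for $\gamma c\,\gamma'^\sT$. The ribbons $\sigma=\sigma_1\circ\gamma$ and $\sigma'=\sigma'_1\circ\gamma'$ are left by part (ii), and again $Z(\sigma)=Z(\gamma)$ and $Z(\sigma')=Z(\gamma')$. By uniqueness in part (i), the two constructions are mutually inverse. They preserve the matrix $[\,\cdot\,]$.
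\end{proof}

The extension with both ribbons trivial contributes $\bB(c)$. Every other extension strictly increases $|U_c|+|V_c|$, which is at most $2d$. We can therefore solve for $\bB(c)$ and iterate at most $2d$ times. The result is the polynomial identity
\begin{equation}\label{eq:fact}
\bY(\theta)=\bL(\theta)\bQ(\theta)\bL(\theta)^\sT .
\end{equation}
Here $\bQ$ is a sum over \emph{histories}. A history is a middle ribbon followed by $j\le2d$ nontrivial extensions. It contributes $(-1)^j[c]$ times the product of its coefficients $a$, where $c$ is the final chain. This chain has at most $4d+1$ ribbons.

\subsection{Norms of the factors}

Projecting a chain $c$ on its two coordinates gives two layered graphs. Let $\kappa_H(c)$ and $\kappa_G(c)$ be their costs. The next inequality is the key to the argument.

\begin{lemma}\label{lem:trade}
If $c$ is the final chain of a history with $\mu$ marked points in total, then
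\[
\kappa_H(c)+\kappa_G(c)\le2|c|-|U_c|-|V_c|+\mu .
\]
\end{lemma}
\begin{proof}
Fix a ribbon $R$ of $c$. Let $I^H,O^H,I^G,O^G\subseteq\supp R$ correspond to the sets $I_i,O_i$ in the two projections. Both $I^H$ and $I^G$ contain $U_R$, and both $O^H$ and $O^G$ contain $V_R$. Put $I=I^H\cup I^G$ and $O=O^H\cup O^G$.

A \emph{separation} is a pair $(A,B)$ with $A\cup B=\supp R$ and no edge between $A\setminus B$ and $B\setminus A$. Its order is $|A\cap B|=|A|+|B|-|\supp R|$. The least order of a separation with $A\supseteq S$ and $B\supseteq T$ is $\sep(S,T)$. Choose optimal separations $(A_1,B_1)$ for $(I^H,O^H)$ and $(A_2,B_2)$ for $(I^G,O^G)$. Then $(A_1\cap A_2,B_1\cup B_2)$ and $(A_1\cup A_2,B_1\cap B_2)$ are separations with the same total order. Therefore
\[
\sep(I^H,O^H)+\sep(I^G,O^G)\ge\sep(U_R,O)+\sep(I,V_R).
\]
For the middle ribbon, the right side is at least $|U_R|+|V_R|$. For a left ribbon $\gamma$ with marked set $T$, we have $\sep(I,V_\gamma)\ge\sep(U_\gamma,V_\gamma)=|V_\gamma|$. The points of $Z(\gamma)$ clash with later ribbons, so they lie in $O$. By \eqref{eq:ext}, $\sep(U_\gamma,O)\ge|U_\gamma|-|T|$. The ribbons on the right are symmetric. Summing over $R$ gives
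\[
\kappa_H+\kappa_G\le\sum_R\big(2|\supp R|-|U_R|-|V_R|\big)+\mu=2|c|-|U_c|-|V_c|+\mu.\qedhere
\]
\end{proof}

The \emph{type} of a chain is its orbit under permutations of $V(H)$ and of $V(G)$. There are boundedly many types with at most $4d+1$ ribbons and $|c|\le K+d$. For each of them,
\begin{equation}\label{eq:type}
\Big\|\sum_{c\text{ of this type}}g(c)\,\bE_{U_c,V_c}\Big\|\le n^{(\kappa_H+\kappa_G)/2-\eps\kappa_H+\eps/2}.
\end{equation}
To see this, let $\alpha,\alpha'$ be the projections of a representative. Relabeling the two coordinates by arbitrary injections produces each chain of the type equally often. So the sum in \eqref{eq:type} is obtained from $\bM_\alpha(H)\otimes\bM_{\alpha'}(G)$ by adding rows, and columns, in groups of at most $d!$, and dividing by a positive integer. Now apply Lemma \ref{lem:norm} to both factors. For $|U|\le2d$ we have $(r_D(H)r_D(G))^{|U|/t}\le n^{\eps/4}$, and another factor $n^{\eps/4}$ absorbs constants and logarithms.

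Let $\bLam$ be the diagonal matrix with entries $n^{|U|/2}$. Let $\bQ^0$ be the sum, at $\theta=1$, of those terms of $\bQ$ in which the first coordinate of every point lies in $\dom U_c\cap\dom V_c$. These terms have $|c|\le(4d+1)d\le K$.

\begin{lemma}\label{lem:bounds}
We have
\begin{gather*}
\|\bL_{\le K}-\bI\|=o(1),\qquad\|\bLam(\bQ_{\le K}-\bQ^0)\bLam\|=o(1),\\
\|\bY_{\le K}-\bL_{\le K}\bQ_{\le K}\bL_{\le K}^\sT\|\le n^{-d-2}.
\end{gather*}
\end{lemma}
\begin{proof}
A left ribbon with $j$ interior points has $\kappa_H=\kappa_G=j$. By \eqref{eq:type}, $\|\bL_j\|\le Cn^{-\eps j+\eps/2}$ for $j\le K$. Since $\bL_0=\bI$, the first claim follows.

The coefficient of $[c]$ in $\bQ$ depends only on the type of $c$. For $|c|\le K$ it is at most $Cn^{-\mu/2}$ in absolute value by \eqref{eq:a}, where $\mu$ is the least number of marks in a history ending in $c$. By \eqref{eq:type} and Lemma \ref{lem:trade}, the type contributes to $\bLam\bQ_{\le K}\bLam$ a matrix of norm at most
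\[
Cn^{(|U_c|+|V_c|)/2-|c|-\mu/2}\cdot n^{(\kappa_H+\kappa_G)/2-\eps\kappa_H+\eps/2}\le Cn^{-\eps\kappa_H+\eps/2}.
\]
By \eqref{eq:costlow}, the terms outside $\bQ^0$ have $\kappa_H\ge1$. This gives the second claim.

Each ribbon is a matching, so $c$ uses at least $|c|/(4d+1)$ vertices of $H$. Hence \eqref{eq:costlow} also gives $\kappa_H\ge|c|/(4d+1)-d$. Thus $\|\bQ_j\|\le Cn^{-\eps j/(4d+1)+\eps d+\eps/2}$ for $j\le K$. By \eqref{eq:fact}, the difference in the third claim is, up to sign, the sum of $\bL_i\bQ_j\bL_k^\sT$ over $i,j,k\le K$ with $i+j+k>K$. Its norm is at most $n^{-\eps K/(4d+1)+d+1}\le n^{-d-2}$.
\end{proof}

\subsection{Positivity on a subspace}

For $A\subseteq V(H)$, let $\Omega_A$ be the set of partial isomorphisms with domain $A$. Let $\cW_A\subseteq{\mathbb R}^{\Omega_A}$ be the orthogonal complement of the span of the functions that depend only on the restriction to some proper subset of $A$. Put $\cW=\bigoplus_{|A|\le d}\cW_A$. We extend its elements by zero to all matchings of size at most $d$.

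\begin{lemma}\label{lem:pos}
For all $\bff\in\cW$, we have $\bff^\sT\bQ_{\le K}\bff\ge\frac12n^{-d}\|\bff\|^2$.
\end{lemma}
\begin{proof}
The matrix $\bQ^0$ is block diagonal, with blocks indexed by domains $A$. By Lemma \ref{lem:bounds}, it suffices to show that $\bff^\sT\bQ^0\bff\ge n^{-|A|}\|\bff\|^2$ for $\bff\in\cW_A$.

Repeat the construction using only points of $A\times V(G)$, with $\theta=1$ and no truncation. Then \eqref{eq:fact} reads $\bY^A=\bL^A\bQ^A(\bL^A)^\sT$. The definition of a history involves only its own points. So $\bQ^A$ and $\bQ^0$ agree on rows and columns with domain $A$.

Let $\varphi$ be a uniformly random injection $A\to V(G)$. It contains a given matching of size $j$ in $A\times V(G)$ with probability $1/(n)_j$. Expanding $w$ therefore gives
\[
\bY^A_{U,V}=\E_\varphi\big[w(\varphi)\,{\bf 1}\{U\cup V\subseteq\varphi\}\big].
\]
The vector $\bff'=((\bL^A)^\sT)^{-1}\bff$ differs from $\bff$ only on matchings of size less than $|A|$. Consequently,
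\[
\bff^\sT\bQ^A\bff=\bff'^\sT\bY^A\bff'=\frac1{(n)_{|A|}}\sum_{\varphi\in\Omega_A}w(\varphi)\big(f(\varphi)+h(\varphi)\big)^2,
\]
where $h$ is a sum of functions of proper restrictions of $\varphi$. Since $w\ge1$ and $\bff$ is orthogonal to $h$, the right side is at least $n^{-|A|}\|\bff\|^2$.
\end{proof}

\subsection{Enforcing the linear constraints}

\begin{lemma}\label{lem:approx}
We have $y_0(\emptyset)=1+o(1)$. Moreover, $y_0$ satisfies each equation in Definition \ref{def:sol}(b) with error at most $\eta=n^{-\eps(K-2d)+1}$.
\end{lemma}
\begin{proof}
The terms of \eqref{eq:y0} for $P=\emptyset$ with $j\ge1$ points contribute $O(n^{-\eps j+\eps/2})$, by \eqref{eq:type}. This proves the first claim.

Fix $P$ and $x\notin\dom P$. Consider a term $F$ of $y_0(P)$, with $j=|P\cup\bigcup F|$. If $F$ uses $x$, it appears with the same weight in $y_0(P\cup\{(x,u)\})$ for exactly one $u$. If it does not use $x$ and $j<K$, it appears for $n-j$ values of $u$, with weight $1/(n)_{j+1}$. So the error is the sum of the terms with $j=K$ that avoid $x$.

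Group these by the isomorphism class of $F$ relative to $P$. Up to a bounded factor, each group is $n^{-K}$ times a product of diagonal entries of two single-layer matrices. Both ends are the projection of $P$, together with the isolated vertex $x$ in the case of $H$. Both costs equal $K-|P|$. By Lemma \ref{lem:norm}, the error is at most $Cn^{-K}n^{(1-\eps)(K-|P|)+\eps/2}\le\eta$.
\end{proof}

To remove this error we use approximately commuting projections, as is done for high-dimensional expanders in \cite{GLL}.

\begin{lemma}\label{lem:fix}
There is a function $y$ that vanishes off partial isomorphisms, satisfies Definition \ref{def:sol}(b) exactly, and has $|y(P)-y_0(P)|\le n^{6d^2}\eta$ for all $|P|\le2d$.
\end{lemma}
\begin{proof}
Fix $A\subseteq V(H)$ with $|A|\le2d$. For $B\subseteq A$ and $P\in\Omega_B$, we first claim that, uniformly,
\begin{equation}\label{eq:marg}
n^{-|A\setminus B|}\sum_{P'\in\Omega_A,\ P'\supseteq P}w(P')=(1+o(1))\,w(P).
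\end{equation}
Sum over all matchings $P'\supseteq P$ with domain $A$, and expand $w(P')/w(P)$. The empty edge set gives the main term. An edge set that covers $j\ge1$ vertices of $A\setminus B$ contributes $O(n^{-j/2+1/4})$, by Lemma \ref{lem:norm} with $U=V=B$. This proves \eqref{eq:marg}.

In particular, every element of $\Omega_B$ extends to $A$. Let $\nu$ be the uniform law on $\Omega_A$. Its marginal $\nu_B$ satisfies $\nu_B(P)=(1+o(1))n^{-|B|}w(P)$. Let $\Pi_B$ be the conditional expectation, in $L^2(\nu)$, given the restriction to $B$. We next claim that
\begin{equation}\label{eq:commute}
\|\Pi_{B'}\Pi_B-\Pi_{B\cap B'}\|=o(1)\qquad\text{for all }B,B'\subseteq A.
\end{equation}
Take $f$ and $h$ of unit norm in the ranges of $\Pi_B$ and $\Pi_{B'}$, with $\Pi_{B\cap B'}f=0$. We must show that $\langle f,h\rangle=o(1)$. By \eqref{eq:marg},
\[
\langle f,h\rangle=n^{-|B\cup B'|}\sum_{P\in\Omega_{B\cup B'}}f(P|_B)\,h(P|_{B'})\,w(P)+o(1).
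\]
Fix $P_0=P|_{B\cap B'}$. Then $w(P)$ equals $w(P|_B)w(P|_{B'})/w(P_0)$ times a kernel between the restrictions to $B\setminus B'$ and $B'\setminus B$. This kernel is zero if the two restrictions have overlapping images, and is otherwise the product of $1+g$ over the cross pairs.

Let $j=|B\setminus B'|+|B'\setminus B|$. The kernel differs from the all-ones matrix by $o(n^{j/2})$ in norm. Indeed, overlapping images affect a fraction $O(1/n)$ of its entries, and Lemma \ref{lem:norm} applies with cost at most $j-1$ to every nonempty set of cross edges. By Cauchy--Schwarz, replacing the kernel by $1$ changes $\langle f,h\rangle$ by $o(1)$. The sum for fixed $P_0$ then factorizes. By \eqref{eq:marg} and $\Pi_{B\cap B'}f=0$, the factor $\sum fw$ is $o(\sum|f|w)$. This proves \eqref{eq:commute}.

Call a family $(\rho_B)_{B\subsetneq A}$ in $L^2(\nu)$ \emph{consistent} if $\Pi_{B'}\rho_B=\rho_{B'}$ whenever $B'\subseteq B$. For such a family, let $\rho=\sum_{B\subsetneq A}(-1)^{|A\setminus B|+1}\rho_B$. For $B'\subsetneq A$, inclusion--exclusion gives
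\[
\sum_{B\subsetneq A}(-1)^{|A\setminus B|+1}\rho_{B\cap B'}=\rho_{B'}.
\]
By \eqref{eq:commute}, the family $(\rho_{B'}-\Pi_{B'}\rho)$ has at most half the maximum norm of the original one. It is again consistent. Iterating and summing yields $\rho^*$ with $\Pi_B\rho^*=\rho_B$ for all $B\subsetneq A$, and $\|\rho^*\|\le C\max_B\|\rho_B\|$.

We now define $y$ by induction on the size $a$ of the domain, starting from $y(\emptyset)=y_0(\emptyset)$. Suppose that it is defined and exactly consistent on domains smaller than $a$, where it differs from $y_0$ by at most $\eta_{a-1}\ge\eta$. Let $|A|=a$. For $B\subsetneq A$, subtract from $y|_{\Omega_B}$ the marginal of $y_0|_{\Omega_A}$ on $B$. By Lemma \ref{lem:approx}, the difference is at most $\eta_{a-1}+an^a\eta$ entrywise. Dividing by $\nu_B\ge n^{-a}$ gives a consistent family $(\rho_B)$. Set $y=y_0+\rho^*\nu$ on $\Omega_A$. This has the required marginals, and we can take $\eta_a=n^{2a+1}\eta_{a-1}$. With $\eta_0=\eta$, we get $\eta_{2d}\le n^{6d^2}\eta$.
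\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $y$ be given by Lemma \ref{lem:fix}, and let $\bY^*=(y(U\cup V))$. This matrix has $O(n^{2d})$ rows. By the choice of $K$ and Lemma \ref{lem:bounds},
\[
\|\bY^*-\bL_{\le K}\bQ_{\le K}\bL_{\le K}^\sT\|\le2n^{-d-2}.
\]
Also, $\bL_{\le K}=\bI+o(1)$ is invertible. By Lemma \ref{lem:pos}, $\bY^*$ is positive definite on the subspace $\{\bff:\bL_{\le K}^\sT\bff\in\cW\}$. So it has at least $\dim\cW$ positive eigenvalues.

On the other hand, the kernel of $\bY^*$ contains the basis vector $\bfe_P$ whenever $P$ is not a partial isomorphism. By Definition \ref{def:sol}(b), it also contains $\bfe_P-\sum_u\bfe_{P\cup\{(x,u)\}}$ for $|P|<d$ and $x\notin\dom P$, where the sum is over the $u$ that give a matching. Hence a function on $\Omega_A$ that depends only on the restriction to $B\subsetneq A$ is congruent, modulo the kernel, to a function on $\Omega_B$. By downward induction on $|A|$, every vector is congruent to an element of $\cW$. So the rank of $\bY^*$ is at most $\dim\cW$.

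It follows that all nonzero eigenvalues of $\bY^*$ are positive. Dividing $y$ by $y(\emptyset)=1+o(1)$ gives the required induced pseudo-copy. \qed

\section{Proofs: certificates}

\subsection{Proof of Corollary \ref{cor:ld}}

Let $F$ have at most $D$ vertices, none isolated. By the hypothesis and hypercontractivity,
\[
\E_{\mu_m}S(F,H)^2\le C\big(\E_{0,m}S(F,H)^4\big)^{1/2}\le Cm^{v(F)}.
\]
So $r_D(H)\le\sqrt m\log n\le n^{1/2-\eps/3}$ with high probability. Apply \eqref{eq:typical} and Theorem \ref{thm:main}, with $\eps/3$ in place of $\eps$, after decreasing $\eps$ if necessary. \qed

\subsection{Proof of Theorem \ref{thm:threshold}}

If $G$ contains $H_n$, then $r_D(G)\ge r_D^*(H_n)$. Together with \eqref{eq:typical}, this proves (i).

For (ii), assume that $r_D(G)\le\sqrt n\log n$. Choose $H'\supseteq H$ with $r_D(H')\le n^{1/2-\eps}$. Theorem \ref{thm:main} gives an induced pseudo-copy of $H'$ in $G$. Its restriction to $V(H)\times V(G)$ is a level-$d$ solution of value $2e(H)$.

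Finally, if $T_d$ certifies $H_n$, then (ii) forces $r_D^*(H_n)>n^{1/2-\eps}$ for large $n$. This exceeds $\sqrt{n'}\log n'$ for $n'=\lfloor n^{1-3\eps}\rfloor$, so (i) applies with $n'$ in place of $n$. \qed

\section{Proofs: motifs with small degrees}

\subsection{Proof of Theorem \ref{thm:quiet}}

We place $H$ inside a larger random graph and bias the new edges so that the signed counts cancel. Let $N=\lceil s^{2+\delta}\rceil$, so that $s^2/N\le N^{-\delta/3}$ for large $s$. Add to $V(H_0)$ two disjoint sets $B$ and $W$, each of $N$ new vertices. Under a reference law with expectation $\E$, the graph $\Gamma$ on these vertices contains $H_0$, and every other edge is present independently with probability $q$.

Let $\cF$ contain one graph from each isomorphism class of connected graphs with between $2$ and $D$ vertices. For a copy $F'$ of such a graph in the complete graph on $V(\Gamma)$, let $\chi(F')=\prod_{e\in E(F')}\widehat\Gamma_e$. A \emph{cluster} is a sequence of copies whose union is connected.

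\begin{lemma}\label{lem:cluster}
Fix $F_1,\dots,F_j\in\cF$ and put $h=\sum_i(v(F_i)-1)/2$. The sum of $|\E\prod_i\chi(F_i')|$ over clusters of copies $F_i'$ of $F_i$ is at most $CN^{h+1}$. The sum over those clusters that contain a given vertex is at most $CN^h$.
\end{lemma}
\begin{proof}
Fix the pattern of overlaps. Let $J$ be the graph, on all vertices of the union, formed by the edges that are covered exactly once. The expectation is bounded, and it vanishes unless all edges of $J$ lie in $H_0$. A component of $J$ with $i$ vertices then has at most $3Ns^{i-1}\le3N^{(i+1)/2}$ placements. It has at most $N^{(i-1)/2}$ if one of its vertices is prescribed. It therefore suffices to show that $v(J)+{\rm comp}(J)\le2h+2$, where ${\rm comp}$ counts components.

Order the copies so that each meets the union of the earlier ones. The first contributes $v(F_1)+1$. Suppose that the next copy $F_i'$ has $a\ge1$ vertices in that union. It adds $v(F_i)-a$ vertices to $J$, and removes edges only between these $a$ vertices. Components avoiding the $a$ vertices are unchanged. Every other vertex, old or new, is afterwards connected to one of them. So the number of components grows by at most $a-1$, and $v(J)+{\rm comp}(J)$ grows by at most $v(F_i)-1$.
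\end{proof}

For $F\in\cF$, $u\in W$ and $\beta\in{\mathbb R}^{\cF}$, define
\[
X_F=N^{-(v(F)+1)/2}\sum_{F'}\chi(F'),\qquad
\xi_u=\sum_{F\in\cF}\beta_FN^{-(v(F)-1)/2}\sum_{F':\ u\in V(F')\subseteq B\cup\{u\}}\chi(F').
\]
In both cases $F'$ ranges over copies of $F$. Given all edges other than those between $W$ and $B$, the variables $\xi_u$ are independent and centered. Consider the signed expectation
\[
\E_\beta\Phi=\E\Big[\Phi\prod_{u\in W}(1+\xi_u)\Big].
\]
When $\Phi$ is a monomial, the factors with $u$ outside its vertex set can be dropped.

\emph{Choice of $\beta$.} The expansion of $\E_\beta X_F$ is a sum over clusters. Each consists of a copy of $F$ and further copies attached at some of its vertices in $W$. By Lemma \ref{lem:cluster}, $\E_\beta X_F$ is a polynomial in $\beta$ of degree at most $D$ with bounded coefficients. Its constant term comes from copies of $F$ in $H_0$, and is at most $C(s^2/N)^{(v(F)+1)/2}\le CN^{-\delta/3}$.

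In a nonzero linear term, the attached copy is contained in the copy of $F$, and the remaining edges of the latter lie in $H_0$. The attached copy avoids $V(H_0)$ and $F$ is connected, so the two copies coincide. The linear part is thus $\lambda_F\beta_F$. Here $\lambda_F$ is $N^{-v(F)}$ times the number of copies of $F$ with one vertex in $W$ and the others in $B$, and it is bounded below by a positive constant.

The map $\beta\mapsto(\beta_F-\lambda_F^{-1}\E_\beta X_F)_{F\in\cF}$ therefore sends a ball of radius $C'N^{-\delta/3}$ into itself, for a suitable constant $C'$ and large $N$. By Brouwer's theorem, there is a $\beta$ in this ball with $\E_\beta X_F=0$ for all $F\in\cF$. We fix this $\beta$.

\emph{Second moments.} A term of $\E_\beta X_F^2$ consists of two copies of $F$ with their attachments. These form either one cluster or two vertex-disjoint clusters. Terms of the first kind total $O(1/N)$, by Lemma \ref{lem:cluster}. Terms of the second kind are exactly the terms of $(\E_\beta X_F)^2$ whose two clusters are disjoint. The remaining terms of $(\E_\beta X_F)^2$ total $O(1/N)$, by the second bound in the lemma. Hence $\E_\beta X_F^2=O(1/N)$.

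\emph{A probability law.} First sample all edges not between $W$ and $B$ from the reference law. Then, independently for each $u\in W$, sample the edges from $u$ to $B$ with density $(1+\xi_u)_+/z_u$ relative to the reference law, where $z_u\ge1$ is the normalization. The graph induced on $V(H_0)$ has the law of $H$.

By hypercontractivity, $\|\xi_u\|_p=O(N^{-\delta/3})$ for each fixed $p$. So each fixed moment of the negative part $(1+\xi_u)_-$ decays faster than any power of $N$. The same then holds for $z_u-1$, and for the difference between the density and $1+\xi_u$. Now $X_F^2$ is a sum of polynomially many bounded monomials, each involving at most $2D$ vertices of $W$. By H\"older's inequality, its mean under the new law is also $O(1/N)$.

Put $R=\sqrt N\log N$. By Markov's inequality, with high probability $|S(F,\Gamma)|\le R^{v(F)}$ for all $F\in\cF$.

\emph{Disconnected graphs.} Let $F$ have at most $D$ vertices, none isolated, and be the disjoint union of nonempty graphs $F_1$ and $F_2$. Then $S(F,\Gamma)$ equals $S(F_1,\Gamma)S(F_2,\Gamma)$ minus the counts of the multigraphs obtained by identifying $j\ge1$ vertices of $F_1$ with vertices of $F_2$. Such a multigraph has $v(F)-j$ vertices, of which at most $j$ are loose. By induction on $v(F)$ and the proof of Lemma \ref{lem:multi}, $|S(F,\Gamma)|\le CR^{v(F)}$.

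Thus $r_D(\Gamma)\le CR\le s^{1+\delta}$ with high probability, and $\Gamma$ contains $H$. The last assertion of the theorem follows because $H$ contains $H_0$. \qed

\subsection{Proof of Theorem \ref{thm:degree}}

For (i), apply Theorem \ref{thm:quiet} with $s=n^{1/2-\eps/2}$ and $\delta=\eps/2$. It gives $r_D^*(H)\le n^{1/2-\eps/4}$ for all the graphs in question. Now use Theorem \ref{thm:threshold}(ii), with $\eps/4$ in place of $\eps$.

For (ii), let $j=\lceil1/(2\eps)\rceil$ and $d=2j+1$. By Hoeffding's inequality and a union bound, with high probability
\begin{equation}\label{eq:codeg}
\Big|\sum_{u}\prod_{i=1}^{2j}\widehat G_{u_iu}\Big|\le\sqrt n\log n
\end{equation}
for all tuples $(u_1,\dots,u_{2j})$ in which some vertex occurs exactly once.

Suppose that a level-$d$ solution $\pE$ has value $2e(H)$. On any $d$ vertices of $H$, it is then a distribution over injections that map edges to edges. Let $A$ and $A'$ be the sides of the biclique, of sizes $a$ and $b$, and put
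\[
\zeta_u=\sum_{x\in A}\sum_{u'}z_{(x,u')}\widehat G_{u'u},\qquad X_u=\sum_{x\in A'}z_{(x,u)} .
\]
The constraints imply $(1-X_u)^2=1-X_u$, so $\pE[(1-X_u)\zeta_u^{2j}]\ge0$. A vertex of $A'$ is adjacent to all of $A$, and therefore
\[
b\,a^{2j}\Big(\frac{1-q}q\Big)^j=\sum_u\pE\big[X_u\zeta_u^{2j}\big]\le\sum_u\pE\,\zeta_u^{2j}.
\]
Expand the right side over tuples in $A^{2j}$. A tuple in which some vertex occurs exactly once contributes at most $\sqrt n\log n$, by \eqref{eq:codeg}. There are at most $Ca^j$ other tuples, and each contributes at most $Cn$. Hence $b\le C(\sqrt n\log n+na^{-j})\le C\sqrt n\log n$. For large $n$, this contradicts $b\ge n^{1/2+\eps}$. \qed

\end{document}
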